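# Local law, complete delocalization and Dyson statistics for a kicked spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ spins with random $p$-body Ising interactions, periodically kicked by a transverse field. The Floquet matrix has dimension $N=2^n$ but depends on only $O((\log N)^p)$ random parameters. Let $p$ be any fixed integer above an absolute constant. Under a condition on the kicks that holds for self-dual and for typical random fields, we prove that the density of quasi-energies is uniform down to the scale $N^{-1}(\log N)^C$. We also prove that all eigenvectors are completely delocalized and thermal, and that the local level statistics converge to the sine process of the orthogonal class.

## 1. Introduction

Wigner proposed random matrices as a model for the levels of an interacting many-body system. Such a system is very far from a Wigner matrix. For $n$ spins the dimension is $N=2^n$, while an interaction that couples at most $p$ spins at a time has only $O(n^p)$ parameters. The prediction is that the levels nevertheless follow Dyson's statistics on the scale $1/N$.

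For Wigner matrices, Erdős, Schlein and Yau [ESY] proved the semicircle law on the scale $N^{-1}(\log N)^8$, together with complete delocalization of the bulk eigenvectors. Dyson statistics followed; see [EY, TV]. They are now known for much sparser models, including regular graphs of fixed degree [O, HHW] and weakly disordered Anderson models in finite volume [YY]. All these ensembles have at least of order $N$ random degrees of freedom.

Much less is known for few-body interactions. For the SYK model of fixed order, a local law holds on scales that are polynomially small in $n$ [BC], and delocalization is known [He]. For kicked Ising systems, Kos, Ljubotina and Prosen [KLP] derived the first terms of the random matrix form factor by treating the $2^n$ interaction phases as independent. The form factor has been computed exactly at fixed times for the self-dual chain [BKP], and for circuits with infinite local dimension [CDC]. These results do not resolve the level spacing.

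In this paper we prove the local law at the optimal scale up to logarithms, complete delocalization, and Dyson statistics for a kicked Ising system with interactions of fixed order.

Let $\mathcal H=(\mathbb C^2)^{\otimes n}$, with basis indexed by $x\in\{\pm1\}^n$. For $S\subset\{1,\dots,n\}$ let $x_S=\prod_{j\in S}x_j$, and let $Z_S$ be the diagonal matrix with entries $x_S$. The Floquet matrix is
$$U=DFD,\qquad D=\exp\Big(-i\sum_{|S|\le p}J_SZ_S\Big),\qquad F=\exp\Big(-i\sum_{j=1}^n\beta_j\sigma_j^x\Big).\tag{1.1}$$
The couplings $J_S$, including the global phase $J_\emptyset$, are independent and uniform on $[0,2\pi)$. The matrix $U$ is symmetric and unitary, and it is conjugate to $FD^2$. We assume two conditions on the deterministic angles $\beta_j$.

- **C1)** $|\sin2\beta_j|\ge n^{-2}$ for all $j$.
- **C2)** $|\cos2\beta_j|\le n^{-1/4}$ for at least $\sqrt n$ sites $j$.

Both hold for the self-dual kick $\beta_j=\pi/4$. For independent uniform angles they hold with probability $1-O(1/n)$. Our results therefore cover all but a vanishing fraction of the parameter space of (1.1).

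*Notation.* We put $\tau=N^{-1}\mathrm{Tr}$ and write $\|\cdot\|$ for the operator norm. For numbers or Hermitian matrices, $A\lesssim B$ means $A\le CB$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-cn^4}$. We always take $n$ sufficiently large.

Write $U=e^{-2i\Lambda}$, and let $\lambda_1,\dots,\lambda_N\in\mathbb R/\pi\mathbb Z$ be the eigenvalues of $\Lambda$. The Green function is $G(z)=\cot(\Lambda-z)$. It satisfies $G(\bar z)=G(z)^*$ and
$$G(z)=i+2i\sum_{t\ge1}e^{2itz}U^t,\qquad \operatorname{Im}z>0.\tag{1.2}$$
The uniform density $1/\pi$ corresponds to $\tau G=i$. Our main results are the following.

**Theorem 1.1.** *There are absolute constants $p_0$ and $C_0$ with the following property. If $p\ge p_0$ and C1), C2) hold, then*
$$\mathbb P\Big\{\sup_{\operatorname{Im}z\ge n^{C_0}/N}|\tau G(z)-i|\ge\frac1n\Big\}\le e^{-n^2}.\tag{1.3}$$
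*Furthermore, for every $E$ the point process*
$$\sum_{\alpha=1}^N\sum_{k\in\mathbb Z}\delta_{N(\lambda_\alpha+\pi k-E)}\tag{1.4}$$
*converges in distribution, as $n\to\infty$, to the $\mathrm{Sine}_1$ process of intensity $1/\pi$, the bulk limit of the GOE.*

**Theorem 1.2.** *Under the same assumptions, fix a unit vector $e$ and a matrix $Y$ with $\|Y\|\le1$. With probability at least $1-e^{-n^2}$, every normalized eigenvector $\psi$ of $U$ satisfies*
$$\|\psi\|_\infty+|\langle e,\psi\rangle|\le\frac{n^{C_0}}{N^{1/2}},\qquad|\langle\psi,Y\psi\rangle-\tau Y|\le\frac1n .$$

The last bound says that every Floquet eigenstate is at infinite temperature. For fixed $p$, both theorems extend, with probability tending to one, to Gaussian couplings of standard deviation at least $\log n$. Indeed, modulo $2\pi$ these are close to uniform in total variation.

The constant $p_0$ given by the proof is very large. We do not treat $p=2$, couplings with mean-field normalization, uniform fields that violate C2), or time-independent Hamiltonians.

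We now describe the idea of the proof. With $m$ random parameters, the natural bound on the error in the self-consistent equation at scale $\eta$ is $m^{-1/2}\eta^{-1}$. This is useless on exponentially small scales. We follow instead the *directions* in which $U$ can be perturbed, compressed to a spectral window of width $\eta$. The induction hypothesis says that these directions behave like free semicircular operators, and that their covariance is that of the GOE. A random change of the couplings of size $\sqrt\eta$ transfers the hypothesis to a window that is smaller by a power of $n$.

There are about $n/\log n$ steps, so the errors must not grow. The key observation is that each error is essentially supported on a subspace of small relative dimension. The new Green function factorizes into geometric series in creation and annihilation operators, and $n$ creation operators move any state out of such a subspace (Lemma 4.1). Only a small part of each series therefore sees the error, and the error contracts. The initial scale is handled by an algebraic property of polynomial phases.

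Several ingredients come from earlier work. Propagation of resolvent bounds along characteristics is used in [SW, CEH], and two-resolvent bounds for thermalization in [CES]. The representation of Gaussian matrices on low levels of Fock space, and the crossing operator $\mathbb R$ below, are as in [BKNPW]; see also [BKM]. The factorization is modelled on the free case [Le]. Recording random phases in Fourier space is an idea of [Z, MH], and few-body phase gates were compared with independent phases in [NKM]. The limit process is identified by a theorem of Bourgade and Huang [BH].

## 2. Proof of Theorem 1.1

Let $\nu$ be a large absolute constant, and set
$$\theta=n^{-\nu},\quad\varepsilon=\theta^\nu,\quad\delta=\varepsilon^\nu,\quad\mu=\delta^{10},\quad\eta_0=\mu^{10},\quad\eta_j=\theta^j\eta_0 .$$
Let $j_*\le n$ be the last index with $N\eta_j\ge1/\delta$. After $\nu$ we choose a large integer $q$, and put $p_0=2q+2$. The exponents in expressions such as $n^C$ and $\theta^{-C}$ never depend on $\nu$ or $q$.

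Among the sites in C2), choose $q$ disjoint blocks of $\ell=\lfloor\sqrt n/q\rfloor$ sites. Let $S_1,\dots,S_m$, with $m=\ell^q$, be the sets consisting of one site from each block. Put $A_a=m^{-1/2}Z_{S_a}$.

We identify an operator $\sum Y\otimes Y'$ on $\mathcal H\otimes\mathcal H$ with the map $Q\mapsto\sum YQ(Y')^t$ on matrices. Define
$$T=\sum_aA_a\otimes A_a-T_{\rm GOE},\qquad T_{\rm GOE}(Q)=\tau(Q)+N^{-1}Q^t .$$
Here $T_{\rm GOE}=\frac2N\sum B\otimes B$, summed over an orthonormal basis of the real symmetric matrices.

### The spectral window

We will use the identities
$$\begin{aligned}G(z_1)-G(z_2)&=\tan(z_1-z_2)\,\big(1+G(z_1)G(z_2)\big),\\ \operatorname{Im}G(z)&=\tfrac12\tanh(2\operatorname{Im}z)\,\big(1+|G(z)|^2\big).\end{aligned}\tag{2.1}$$
Given a scale $\eta$, define
$$\mathcal C_\eta=\{z:|\operatorname{Im}z|\ge\max(\eta,|\operatorname{Re}z|)\},\qquad d=N\eta,\qquad\mathrm{tr}=d^{-1}\mathrm{Tr},$$
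$$w=w_\eta=(1+|G(i\eta)|^2)^{1/2},\qquad\Omega=\eta w,\qquad M(z)=G(z)w^{-1}.$$
Since $w^2=\cosh2\eta/(\sin^2\Lambda+\sinh^2\eta)$, we have
$$1\le w\lesssim\eta^{-1},\qquad\|M(z)\|\lesssim1\ \text{ on }\mathcal C_\eta,\qquad1\lesssim\sum_y\operatorname{Im}M(iy).\tag{2.2}$$
Such sums always run over the $O(n)$ values $y=2^k\eta\le1$, $k\ge0$.

Let $\mathcal M$ be the space of matrices with scalar product $\mathrm{tr}(Q^*Q')$. We write $\|\cdot\|_2$ for the Hilbert norm on $\mathcal M$ and on its tensor products. Let $\Omega^*$ be the functional $Q\mapsto\mathrm{tr}(\Omega Q)$, and let $\Pi=\Omega\Omega^*$. For a matrix $Y$ put
$$u(Y)=\frac{\tau(w^2Y)}{\tau(w^2)},\qquad\mathring Y=Y-u(Y),\qquad\hat Y=\sqrt\eta\,w^{1/2}\mathring Yw^{1/2}.$$
Subtracting $u(Y)$ amounts to projecting orthogonally to $\Omega$. On tensors the hat acts on each factor. Finally, let
$$V_a=\hat A_a,\qquad\mathbb S(Q)=\sum_aV_aQV_a,\qquad\mathbb R(Q)=\sum_{a,c}e_{ca}\otimes V_aQV_c,$$
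where the $e_{ca}$ are matrix units on $\mathbb C^m$.

When $\tau G$ is close to $\pm i$ on $\mathcal C_\eta$, (2.1) and (2.2) give $\mathrm{tr}\,\Omega^2=1+o(1)$ and $\mathrm{tr}\,\Omega\lesssim n$. Computing $\hat T_{\rm GOE}$ then yields
$$\mathbb S(Q)=\Pi(Q)+d^{-1}\Omega Q^t\Omega+d^{-2}(\Omega_1Q\Omega+\Omega Q\Omega_1)+\hat T(Q).\tag{2.3}$$
The third term comes from the centering. In it, $\Omega_1$ is a combination of $\Omega$ and $\Omega^3$ with bounded coefficients.

Write $M_{12}=M(z_1)\otimes M(z_2)$, acting on $\mathcal M$. A finite family of matrices $Y$ is called *$\mathfrak a$-regular* if, for all $z_1,z_2\in\mathcal C_\eta$,
$$|\langle\hat Y,M_{12}\hat Y\rangle|\le\mathfrak a^2,\qquad\|\Omega^*M_{12}\hat Y\|_2\le\theta^{1/4}\mathfrak a.\tag{2.4}$$
For the tensor $T$ we use the same definition, with $M_{12}\otimes M_{34}$ in the first bound and with $\Omega^*M_{12}$ acting on one factor in the second. By (2.2), regularity implies $\|\hat Y\|_2\lesssim n\mathfrak a$ and $\|\hat T\|_2\lesssim n^2\mathfrak a$.

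A symmetric unitary $U$ is *good at level $j$* if the following hold for $\eta=\eta_j$ and all $z\in\mathcal C_\eta$.

- **(H1)** $|\tau G(z)-i\operatorname{sgn}\operatorname{Im}z|\le(j+1)\sqrt\varepsilon$.
- **(H2)** $\|\mathbb S(M(z))-\tau(G(z))\Omega\|+\|\mathbb R(M(z))\|\le\varepsilon$.
- **(H3)** $\hat T(M(z))=c(z)\Omega+Y(z)$, with $|c(z)|\le2j\mu/\varepsilon$ and $\|Y(z)\|_2\le\mu/\varepsilon$.
- **(H4)** $\hat T=c\,\Pi+T_1$, with $c$ real, $|c|\le j\mu/\theta$ and $\|T_1\|\le\mu$.
- **(H5)** The family $(A_a)$ is $2(1+1/n)^j$-regular. The tensor $T$ is $(1+1/n)^jh$-regular, where $h^2=\mu^6+\mu^2\varepsilon^{-1}d^{-2}$.

The next two lemmas are proved in Sections 3 and 4.

**Lemma 2.1.** *The matrix (1.1) is good at level $0$ w.o.p.*

**Lemma 2.2.** *Let $U$ be deterministic and good at level $j<j_*$. Let $X=\sqrt{\eta_j}\sum_ag_a\mathring A_a$, where the $g_a$ are independent standard Gaussians. Then $U'=e^{-iX}Ue^{-iX}$ is good at level $j+1$ w.o.p.*

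### The local law

Let $\mathcal N_j$ be the set of $J$ for which $U(J)$ is not good at level $j$. If $U=U(J)$, then $U'=U(J')$, where
$$J'_{S_a}=J_{S_a}+\sqrt{\eta/m}\,g_a,\qquad J'_\emptyset=J_\emptyset-\sqrt\eta\sum_ag_au(A_a),$$
and the other couplings are unchanged. Fix $g$ with $|g|\le N$, and fix all couplings except $J_\emptyset$. The circle map $J_\emptyset\mapsto J'_\emptyset$ has degree one, so it is onto. Its Lipschitz constant is at most $N^C$. Hence
$$\mathbb P(J\in\mathcal N_{j+1})\le N^C\,\mathbb P(J'\in\mathcal N_{j+1})\le N^C\big(\mathbb P(J\in\mathcal N_j)+e^{-cn^4}\big).\tag{2.5}$$
Since $j_*\le n$, the matrix $U$ is good at level $j_*$ w.o.p. The law of $U$ is invariant under multiplication by a phase. A union bound over a grid of energies of spacing $\eta_{j_*}$ now gives (1.3).

### The local statistics

We may take $E=0$. The function $s(\zeta)=\tau G(\zeta/N)$ is a Nevanlinna function whose representing measure is (1.4).

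We use Theorem 1.9 of [BH] with $\beta=1$. It concerns random Nevanlinna functions $s$ whose representing measures are locally finite sums of unit masses, and events $\Xi$ of probability tending to one on which $s(\zeta)$ has all moments. Write $s_l=s(\zeta_l)$. Suppose that for each $k\ge1$, locally uniformly in $\zeta_1,\dots,\zeta_k\notin\mathbb R$,
$$\mathbb E\,1_\Xi\Big[(s'(\zeta_1)+s_1^2+1)\prod_{l\ge2}s_l+2\sum_{l\ge2}\partial_{\zeta_l}\frac{s_1-s_l}{\zeta_1-\zeta_l}\prod_{r\ne1,l}s_r\Big]=o(1)\Big(1+\mathbb E\,1_\Xi\max_l|s_l|^{k+1}\Big).\tag{2.6}$$
The theorem states that the measures then converge to $\mathrm{Sine}_1$ in distribution, for the vague topology.

Let $\Xi$ be the event that $U$ is good at level $j_*$, and let $\eta=\eta_{j_*}$. Thus $\delta^{-1}\le d\le\delta^{-2}$. Put
$$G_l=G(\zeta_l/N),\quad G_0=G(i\eta),\quad P=\operatorname{Im}G_0,\quad f=G_1-G_0,\quad\Phi=\prod_{l\ge2}s_l .$$
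On the torus of couplings, consider the vector fields $\nabla_a=m^{-1/2}\partial_{S_a}-u(A_a)\partial_\emptyset$. We have $\nabla_aG=-G\mathring A_aG-\mathring A_a$. For any derivative $\partial$, we also have $\partial u(A_a)=\tau((\partial P)\mathring A_a)/\tau P$. Define
$$\mathcal A(Y,Y')=\sum_a\tau(Y\mathring A_aY'\mathring A_a),\qquad\mathcal B(Y,Y')=\sum_a\tau(Y\mathring A_a)\,\tau(Y'\mathring A_a).$$
The divergence of $\Phi\sum_a\tau(f\mathring A_a)\nabla_a$ has mean zero. Written out, this is
$$\mathbb E\Big[\Big(\mathcal A(f,G_1+G_0)+\frac{\mathcal B(f,\partial_\emptyset P)-2\tau(f)\mathcal A(P,\operatorname{Re}G_0)}{\tau P}\Big)\Phi+\sum_{l\ge2}\mathcal B(f,1+G_l^2)\prod_{r\ne1,l}s_r\Big]=0.\tag{2.7}$$
The integrand is at most $N^{C_k}$, so the complement of $\Xi$ contributes $o(1)$.

On $\Xi$, for the arguments that occur in (2.7), formula (2.3) gives
$$\begin{aligned}\mathcal A(Y,Y')&=\tau Y\,\tau Y'+N^{-1}\tau(YY')+O\big((Nd)^{-1}\tau|YY'|\big)+o(1),\\ \mathcal B(Y,Y')&=2N^{-2}\tau(YY')+O\big((Nd)^{-1}\tau|Y|\,\tau|Y'|\big)+o(1).\end{aligned}$$
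The terms $o(1)$ are the contributions of $\hat T$. To bound them, note that $|f|+P\lesssim d\eta w^2$ and $|1+G_l^2|+|\partial_\emptyset P|\lesssim d^2w^2$. Writing $G_1+G_0=f+2G_0$, we see from (H3) and (H4) that they are at most $n^Cd^3\mu/\varepsilon$.

By (2.1) and the Schwarz inequality, $\tau(1+|G_l|^2)\lesssim N|s_l|$ and $\tau|f|\lesssim\sqrt{d|s_1|}$. Moreover $\tau G_0=i+o(1)$ and $N^{-1}\tau(1+G_1^2)=s'(\zeta_1)$. It follows that the coefficient of $\Phi$ in (2.7) is
$$s_1^2+1+s'(\zeta_1)+o(1)(1+|s_1|).$$
Differentiating the first identity in (2.1), we also get
$$\mathcal B(f,1+G_l^2)=2\,\partial_{\zeta_l}\frac{s_1-s_l}{\zeta_1-\zeta_l}+o(1)(1+|s_1|)(1+|s_l|).$$
This proves (2.6), and with it Theorem 1.1. ∎

## 3. Proof of Lemma 2.1

In this section $\eta=\eta_0$, and all times satisfy $|t|\le t_1=\eta_0^{-9}$. A quantity is *negligible* if it is $O(n^{-cq})$ for an absolute $c>0$. Since $q$ is chosen last, this property survives multiplication by $\eta_0^{-C}$.

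**Step 1: Fourier space.** We regard functions of $J$ as multiplication operators on $L^2(dJ)\otimes\mathcal H$, with basis $e^{ik\cdot J}\otimes x$. Put
$$\varphi(x)=(x_A)_{|A|\le q+1},\qquad W_k=(k_{A\triangle A'})_{|A|,|A'|\le q+1}.$$
The operator $D^r$ fixes $x$ and replaces $W_k$ by $W_k-r\varphi(x)\varphi(x)^t$. In Steps 1–3, norms are taken on the span of the basis vectors with $\operatorname{rank}W_k\lesssim K_0=n^{q/20}$.

We use the following elementary fact. If $W$ is real symmetric, the vectors $\varphi_i$ are linearly independent modulo its range, and all $c_i\ne0$, then
$$\operatorname{ran}\Big(W+\sum_ic_i\varphi_i\varphi_i^t\Big)=\operatorname{ran}W+\operatorname{span}(\varphi_i).\tag{3.1}$$

Let $\mathcal Q_k$ be the set of $x$ with $\varphi(x)\in\operatorname{ran}W_k$. Let $\mathcal Q_k^+\supset\mathcal Q_k$ be the set of $x$ such that $\varphi(x)-c\varphi(x')\in\operatorname{ran}W_k$ for some $x'\ne x$ and some real $c$. Denote the corresponding projections by $Q$ and $Q^+$.

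These sets are small. Put $\varphi_0(x)=(x_A)_{|A|\le q}$. There are $2n$ linear maps sending $\varphi(x)$ to $\frac12(1\pm x_j)\varphi_0(x)$. If $x\ne x'$, one of them kills $\varphi(x')$ and sends $\varphi(x)$ to $\varphi_0(x)$. Hence $\varphi_0(\mathcal Q_k^+)$ spans a space of dimension $O(nK_0)$. This has two consequences.

(a) *We have $|\mathcal Q_k^+|\le\exp(n^{1/3})$.* Otherwise, by the Sauer–Shelah lemma, $\mathcal Q_k^+$ would realize all sign patterns on some $r=\lfloor n^{1/4}\rfloor$ coordinates. The dimension would then be at least $\binom rq\gg nK_0$.

(b) *For $r\le q$, at most $O(nK_0)$ points of $\mathcal Q_k^+$ lie at Hamming distance $r$ from a given point.* Each point of such a sphere is singled out on it by a polynomial of degree $r$. The corresponding vectors $\varphi_0$ are therefore independent.

By C2), $\max|F_{xx'}|\le0.8^{\sqrt n}$. So (a) shows that $Q^+F^{\pm1}Q^+$ is negligible. By (3.1), $D^r$ maps the range of $1-Q$ into that of $Q$ whenever $r\ne0$. Alternating these two facts, we find that
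$$(1-Q)\,D^{r_1}F^{\pm1}D^{r_2}\cdots F^{\pm1}D^{r_l}\,(1-Q)\ \text{ is negligible}\tag{3.2}$$
for nonzero $r_i$ and $l\le t_1+1$.

**Step 2: one copy of $\mathcal H$.** Let $v_i=\ell^{-1/2}\sum_je_j\otimes Z_j$, summed over the $i$-th block. Let $v_I=\bigotimes_{i\in I}v_i$, and let $v$ be the product over all blocks. These are isometries. Put
$$\mathcal S(Y)=\sum_aA_aYA_a=v^*Yv,\qquad\mathcal R(Y)=\sum_{a,c}e_{ca}\otimes A_aYA_c .$$
The operator $\mathcal R(Y)$ also has the form $v^*Yv$, with the two factors $v$ using different copies of $\mathbb C^m$. Finally, let
$$F_1=\mathcal S(F)F^{-1}=\frac1m\sum_a\prod_{j\in S_a}e^{2i\beta_j\sigma_j^x}.$$
We claim that
$$Q^+F^{\pm1}v_I\quad(|I|\ge q/2)\qquad\text{and}\qquad Q^+F_1\qquad\text{are negligible.}\tag{3.3}$$
Indeed, at each chosen site $F^{\pm1}Z_jF^{\mp1}$ is the sum of a diagonal matrix of norm at most $n^{-1/4}$ and a spin flip with weights of modulus at most one. Expand the product over $I$. By (b), a term with flips in $r$ prescribed blocks has squared norm $\lesssim n^{-(|I|-r)/2}\,nK_0\ell^{-r}\lesssim n^{1-q/5}$. The same argument, with the Schwarz inequality in $a$, applies to $F_1$.

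Now $D$ commutes with $v_I$, and $F$ commutes with $F_1$. By (3.2) and (3.3), the operators
$$\mathcal S(U^t),\qquad\mathcal R(U^t),\qquad v_I^*U^tv_I,\qquad(DF_1)^*U^t(DF_1)\tag{3.4}$$
are negligible for $|t|\ge2$ and $|I|\ge q/2$.

If $Y$ is deterministic and $\|Y\|\le1$, then $\tau(Y^*1_{\mathcal Q_k}Y)\le|\mathcal Q_k|/N$. Applying (3.2) between the vectors $1$ and $Y$ of $\mathcal H\otimes\mathcal H$, we see that
$$\tau(U^tY)\ \text{ is negligible for }t\ne0.\tag{3.5}$$

**Step 3: two copies.** Let $\Pi_0(Y)=\tau(Y)1$. We claim that, up to a negligible error,
$$\mathcal S\,(U^t\otimes U^{t'})\,\mathcal S=1_{t=-t'}\,\Pi_0\qquad\text{if }\max(|t|,|t'|)\ge n^5.\tag{3.6}$$
Assume $|t|\ge|t'|$, and let $\sigma,\sigma'$ be the signs of $t,t'$. Subscripts $L,R$ indicate the two copies. The outermost factors $D^{\pm1}$ commute with $\mathcal S$. Since $\mathcal S=v_R^*v_L$, the operator $Q_L^+F_L^{\pm1}\mathcal S$ is negligible by (3.3), and similarly on the right. If $|t'|\le1$, the claim follows from (3.2).

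Otherwise we follow the evolution of a state, omitting negligible errors. Let $\Delta$ be the projection onto $x=x'$, and let $\mathbb F=F^\sigma\otimes F^{\sigma'}$. Call a state *fresh* if both $Q_L^+$ and $Q_R^+$ annihilate it. The range of $\mathbb F\mathcal S$ is fresh. So is the range of $\mathbb F\Delta$, by (a) and the bound on the entries of $F$.

By (3.1), $D^{2\sigma}\otimes D^{2\sigma'}$ sends the part $x\ne x'$ of a fresh state into the range of $Q_LQ_R$. It does the same to the part $x=x'$ if $\sigma=\sigma'$. If $\sigma=-\sigma'$, it fixes that part.

A state in the range of $Q_LQ_R$ stays there when $D^{\pm2}F^{\pm1}$ acts on either copy, because the range of $W_k$ only grows. Such a state is killed by the final factor $\mathcal S\mathbb F$. Thus only the history that remains on the diagonal can contribute, and only if $\sigma=-\sigma'$.

If $|t|>|t'|$, the remaining steps on the left copy move this history into the range of $Q_L$, and it is killed as well. If $t=-t'$, it contributes $\mathcal S\mathbb F(\Delta\mathbb F\Delta)^{|t|-2}\mathbb F\mathcal S$. Here $\Delta\mathbb F\Delta$ is the Markov matrix $(|F_{xx'}|^2)$, whose eigenvalues are $\prod_{j\in S}\cos2\beta_j$. By C1), its power equals $\Pi_0+O(e^{-n/3})$. This proves (3.6).

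**Step 4: conclusion.** Each negligible operator $Y$ in (3.4)–(3.6) is multiplication by a function of $J$. It changes $\operatorname{rank}W_k$ by $O(t_1)$. Since $n^4t_1\ll K_0$, the expected normalized trace of $(Y^*Y)^{n^4}$ is at most the $2n^4$-th power of a negligible number. By Markov's inequality, (3.4)–(3.6) hold w.o.p. as bounds on matrix norms.

We also have $\tau|F_1|^2\le(n^{-1/2}+\ell^{-1})^q$. By (1.2), the quantity $\tau|\mathcal S(G(z))\mp i|^2$ is therefore negligible on $\mathcal C_\eta$. Bessel's inequality gives $\sum_a|\tau(YA_a)|^2\le\tau|Y|^2/m$. Thus the centering of the $A_a$ has negligible effect, and the second expression in (2.4) is negligible for $(A_a)$. Finally, $(\tau\otimes\tau)(T^2)\lesssim1/m$. Together with (2.3), these facts give (H1), (H3) and (H5).

In (H2), only the terms $|t|\le1$ of (1.2) remain. By (3.4) and (2.2),
$$\|w^{1/2}v_I\|^2+\|w^{1/2}DF_1\|^2\lesssim n.$$
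Since $\mathcal S(U)=DF_1FD$, the terms $\mathcal S(U^{\pm1})$ contribute $O(\sqrt{n\eta})$. For $|t|\le1$, commutativity of different sites gives
$$\mathcal R(F^t)F^{-t}=\bigotimes_{i=1}^q\big(F^tv_iF^{-t}v_i^*+O(1/\ell)\big).$$
Expand this product. The terms with more than $q/2$ error factors are negligible. Every other term contributes to $\mathcal R(U^t)$ an operator with left factor $U^tv_I$, where $|I|\ge q/2$. Its contribution to (H2) is again $O(\sqrt{n\eta})$.

For (H4), let $Q_0$ be the spectral projection onto $|\mathcal S-\Pi_0|>\eta^2$. Since $\mathcal S\Pi_0=\Pi_0$, we have $Q_0=B\mathcal S$ with $\|B\|\le\eta^{-2}$ and $B\Pi_0=0$. Now (3.6) and (2.2) give $\|Q_0(w\otimes w)Q_0\|\le n^C$. Hence $\|\hat T\|\le n^C\eta\le\mu$. ∎

## 4. Proof of Lemma 2.2

Unprimed objects refer to $U$ at scale $\eta=\eta_j$. Primed objects refer to $U'$ at scale $\eta'=\theta\eta$. It suffices to treat fixed spectral parameters, because a net of $N^C$ points approximates $G'$ on $\mathcal C_{\eta'}$ to any fixed power of $1/N$.

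**Step 1: preliminary bounds.** By (2.2), (2.3) and the hypotheses,
$$\begin{gathered}\|\mathbb S-\Pi\|+\|\mathbb S\|_2+\|\mathbb S(M)-\tau(G)\Omega\|_2\lesssim\delta,\\ \mathbb S(1)\lesssim n(\Omega+\varepsilon),\qquad\|\mathbb S(1)\|_2\lesssim n.\end{gathered}\tag{4.1}$$
The Gram matrix $\Gamma_{ac}=\mathrm{tr}(V_aV_c)$ has Hilbert–Schmidt norm $\|\mathbb S\|_2$. For unit vectors $\xi,\xi'$ we have $\sum_a|\langle\xi,V_a\xi'\rangle|^2=\langle\xi,\mathbb S(\xi'\xi'^*)\xi\rangle\lesssim\delta$. Therefore
$$\Big\|\sum_at_aV_a\Big\|\lesssim\sqrt\delta\,|t|,\qquad t\in\mathbb C^m.\tag{4.2}$$

Let $z\in\mathcal C_{\eta'}$. By (H1) and Brouwer's theorem, there is a point $\omega=\omega(z)$ within $2n\sqrt\varepsilon\,\eta$ of $z+i\eta\operatorname{sgn}\operatorname{Im}z$ such that
$$\omega=z+\eta s,\qquad s=\tau G(\omega).$$
It lies in $\mathcal C_\eta$, at distance at least $\theta\eta/2$ from the boundary. We choose $\omega(\bar z)=\overline{\omega(z)}$. From now on $M=M(\omega)$, and $M_{12}$ is formed from $\omega_1,\omega_2$. Put
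$$V=\sum_ag_aV_a,\qquad H=1+(V+s\Omega)M,\qquad\mathcal G(z)=w^{-1/2}G'(z)w^{-1/2}.$$

For any nonreal $\omega$, and $X_1=X+\omega-z$, we have the exact identity
$$G'(z)\big(\cos X_1+\sin X_1\,G(\omega)\big)=\cos X_1\,G(\omega)-\sin X_1.\tag{4.3}$$
To check it, multiply on the right by $1-e^{2i\omega}U$.

Let $y_0=n^3\eta$, and let $c_0$ be a small constant. Let $\mathcal K$ be the symmetric convex set of $g$ on which
$$\|X\|\le\eta^{2/5},\qquad\|V\|\le n^2,\qquad\|w_{y_0}^{1/2}Xw_{y_0}^{1/2}\|\le c_0 .$$
For Hermitian $B_a$, the noncommutative Khintchine inequality gives $\mathbb E\|\sum g_aB_a\|\lesssim\sqrt n\,\|\sum B_a^2\|^{1/2}$. By (4.1), the three norms above have means $O(\sqrt{n\eta})$, $O(n)$ and $O(n^{-1/2})$. By (4.2), the gauge of $\mathcal K$ is $O(\sqrt\delta)$-Lipschitz. Gaussian concentration gives $\mathbb P(\mathcal K^c)\le e^{-c/\delta}$.

We claim that on $2\mathcal K$
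$$\|\mathcal G(z)\|\lesssim n^3/\theta,\qquad\|H^{-1}\|\le\theta^{-2},\qquad\mathcal G(z)=MH^{-1}+O(\eta^{1/7}).\tag{4.4}$$
For $z\in\mathcal C_{y_0}$, use (4.3) with $\omega=z$ and a Neumann series with the weight $w_{y_0}$. This gives $\|\mathcal G(z)\|\lesssim1$. For the remaining $z$, (2.1) gives $|G'(z)-G'(iy_0)|\lesssim(y_0/\eta')\operatorname{Im}G'(iy_0)$, which proves the first bound. Taylor expansion of (4.3) gives $\mathcal GH=M+O(\eta^{1/6})$. Then $1-(V+s\Omega)\mathcal G$ is an approximate left inverse of $H$, and the other two bounds follow.

Expanding (4.3) in the norm $\|\cdot\|_2$ gives, w.o.p.,
$$\|\mathcal G-M\|_2\lesssim\theta^{-C}(1+\|V\|_2+\|X\|_2)\le\theta^{-C}.\tag{4.5}$$
Here we used $\mathbb E\|X\|_2^2\le4$, and $\mathbb E\|V\|_2^2\lesssim n^2$ from (H5).

To change scale, let $W=(w')^{1/2}w^{-1/2}$ and $\mathbb WQ=WQW^*$. By (2.2) at scale $\eta'$,
$$W^*W\lesssim\sum_y\operatorname{Im}\mathcal G(iy),\qquad\|W\|^2\lesssim n^4/\theta.\tag{4.6}$$
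A tilde will denote an object formed with the new weight and the old centering. Then
$$\tilde Y=\sqrt\theta\,\mathbb W\hat Y,\quad\tilde T=\theta\,\mathbb W\hat T\mathbb W^*,\quad\Omega'=\theta\,\mathbb W\Omega,\quad W^*M'W=\mathcal G,\quad\mathrm{tr}'=\theta^{-1}\mathrm{tr}.\tag{4.7}$$
Recentering is the orthogonal projection away from $\Omega'$.

**Step 2: factorization in Fock space.** Define the matrix polynomial
$$\mathsf G=M\sum_{k\le\theta^{-5}}(1-n^{-6}H^*H)^k\,n^{-6}H^* .$$
It has degree at most $\theta^{-6}$ in $g$. On $\mathcal K$ it satisfies $\mathsf GH=M+O(e^{-n})$.

Let $a_c=\partial/\partial g_c$ and $a_c^*=g_c-a_c$, acting on Gaussian $L^2$. Let $\mathcal F_k$ be the space of vector-valued polynomials of degree at most $k$. Write $\|\cdot\|_{(k)}$ for the norm of an operator restricted to $\mathcal F_k$. Put $K=\theta^{-20}$.

All operators below are polynomials of degree $O(K)$ in $a,a^*$. Unless a level is displayed, bounds on them are meant on $\mathcal F_{CK}$, for every fixed $C$. Such bounds can be multiplied, and they pass to adjoints.

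Hypercontractivity gives $\|\xi\|_{L^4}\le3^{k/2}\|\xi\|_{L^2}$ on $\mathcal F_k$. Since $\mathbb P(\mathcal K^c)\le e^{-c/\delta}$ and $1/\delta\gg K$, the bounds $\|\mathsf G\|\lesssim\theta^{-2}$ and $\mathsf GH=M+O(e^{-n})$ also hold in this operator sense.

Let $b=\sum_ca_cV_c$, so that $V=b+b^*$. Let $\alpha=\sum_ce_c\otimes a_c$, so that $\|\alpha\|_{(k)}\le\sqrt k$. The commutation relations and (H2) give
$$\mathcal E:=bMb^*-s\Omega=\big(\mathbb S(M)-s\Omega\big)+\alpha^*\mathbb R(M)\alpha,\qquad\|\mathcal E\|_{(k)}\le(k+1)\varepsilon.\tag{4.8}$$
The same holds at every point of $\mathcal C_\eta$.

We now show that the powers of $b^*M$ decay. Let $P=|\operatorname{Im}M|$. By (2.1), (2.2) and (4.8),
$$M^*\Omega M\le(1-\theta/3)P,\qquad bPb^*\le(1+2n\sqrt\varepsilon)\Omega+CK\varepsilon,\qquad bb^*\lesssim n(\Omega+K\varepsilon).$$
With $L=(P+\theta n^{-2})^{1/2}$, these imply
$$M^*bL^2b^*M\le(1-\theta/8)L^2,\qquad M^*bb^*M\lesssim nL^2.$$
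Consequently
$$\|Lb^*ML^{-1}\|\le1,\qquad\|(Mb^*)^r\|+\|(bM)^r\|\lesssim n\,e^{-\theta r/16}.\tag{4.9}$$

Define
$$\mathcal O=\sum_{r\le\theta^{-2}}(-bM)^r,\qquad\mathcal O^\dagger=\sum_{r\le\theta^{-2}}(-Mb^*)^r,\qquad\mathsf G_0=\mathcal O^\dagger M\mathcal O .$$
The first two operators invert $1+bM$ and $1+Mb^*$ up to exponentially small errors, which we omit. Since $H=(1+bM)(1+b^*M)-\mathcal EM$, we obtain
$$\mathsf G=\mathsf G_0+\mathsf G\,\mathcal E\,\mathsf G_0.\tag{4.10}$$

We also need a formula for $\mathfrak G=\mathsf G(z_1)\otimes\mathsf G(z_2)$. The two copies satisfy $[b_L,b_R^*]=\mathbb S$. Hence
$$\mathcal O_L\mathcal O_R^\dagger=\mathcal O_R^\dagger\mathcal O_L+\mathcal O_R^\dagger\mathcal O_L\,M_R\,\mathbb S\,M_L\,\mathcal O_L\mathcal O_R^\dagger .$$
By (4.1), we may replace $\mathbb S$ by $\Pi$ here. Since $\Pi$ has rank one, (4.2) gives $\|b_LM_L\Pi\|+\|\Pi M_Lb_L^*\|\lesssim\sqrt{K\delta}$. We may therefore replace $\mathcal O_L\Pi$ by $\Pi$, and then by $\Pi\mathcal O_L^\dagger$. With (4.10), this gives
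$$\mathfrak G=\mathcal O_L^\dagger M_L\mathcal O_R^\dagger M_R\,\big(\mathcal O_L\mathcal O_R+\Pi\,\mathfrak G\big)+O(\theta^{-C}\varepsilon).\tag{4.11}$$
In statements that hold w.o.p., (4.4) lets us identify $\mathsf G$ with $\mathcal G$, and $\mathfrak G$ with $\mathcal G(z_1)\otimes\mathcal G(z_2)$.

**Step 3: escape from small subspaces.** Let $b_0=b$, and let $b_1$ be the same operator built from an independent set of Gaussian variables. Put
$$\mathcal E_{il}=b_iMb_l^*-1_{i=l}\,s\Omega=1_{i=l}\big(\mathbb S(M)-s\Omega\big)+\alpha_l^*\mathbb R(M)\alpha_i .$$
A *word* is a product of at most three runs $(M(\omega(z))b_i^*)^r$ with $r\le\theta^{-2}$. The values of $z$ and $i$ may differ between runs. Its *length* is the number of creation operators in it. By (4.9), every word has norm at most $n^C$.

Let $\gamma=\delta^{1/10}$, and let $\mathcal Z$ be any finite-dimensional Hilbert space. Write $\mathrm{tr}_1=\mathrm{tr}\otimes\mathrm{id}$ for the partial trace on $\mathcal H\otimes\mathcal Z$. A deterministic projection $Q$ on this space is *thin* if $\|\mathrm{tr}_1Q\|\le\gamma^2$.

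**Lemma 4.1.** *Let $\mathcal W$ be a word.*

*(a) If $Q_0$ is thin and $\mathcal W$ has length at least $n$, then $\|Q_0\mathcal W\|\le\theta^{-C}\gamma$.*

*(b) If $\mathcal W$ has length greater than $2n$, then $\|\mathcal E_{il}\mathcal W\|\le\theta^{-C}\gamma$.*

*Proof.* (a) Insert $L^{-1}L$ inside each run. By (4.9), this writes $\mathcal W=\mathsf T_1\cdots\mathsf T_k$ with $\mathsf T_r=B_rb_{i_r}^*\tilde B_r$. The matrices $B_r,\tilde B_r$ are deterministic, with norms $O(1/\theta)$. All but at most six of the $\mathsf T_r$ are contractions.

Define recursively
$$Y_r=\tilde B_r^*\,(\mathbb S-\Pi)(B_r^*Q_{r-1}B_r)\,\tilde B_r,\qquad Q_r=1(|Y_r|>\gamma^2).$$
The map $Q_{r-1}\mapsto Y_r$ acts on the factor $\mathcal M$ alone, and has norm at most $\theta^{-C}\delta$ there. Applying this bound to each block gives the operator inequality
$$\mathrm{tr}_1Q_r\le\gamma^{-4}\,\mathrm{tr}_1Y_r^2\le\gamma^{-4}\theta^{-C}\delta^2\,\mathrm{tr}_1Q_{r-1}\le\tfrac18\,\mathrm{tr}_1Q_{r-1}.$$
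Every vector has Schmidt rank at most $N$, so a nonzero projection satisfies $\|\mathrm{tr}_1Q\|\ge N^{-2}$. Hence $Q_n=0$.

For deterministic $Y_c$ we have $\|\sum_ca_c^*Y_c\|^2\lesssim K\|\sum_cY_c^*Y_c\|$. Therefore
$$\|Q_{r-1}\mathsf T_r(1-Q_r)\|^2\lesssim K\big(\gamma^2+\theta^{-C}\|\mathrm{tr}_1Q_{r-1}\|\big)\le\theta^{-C}\gamma^2 .$$
Claim (a) now follows from the identity
$$Q_0\mathcal W=\sum_{r=1}^nQ_0\mathsf T_1Q_1\cdots Q_{r-1}\mathsf T_r(1-Q_r)\,\mathsf T_{r+1}\cdots\mathsf T_k .$$

(b) By (4.1), the projection onto $|\mathbb S(M)-s\Omega|>\gamma$ is thin. So (a) handles the first term of $\mathcal E_{il}$.

For $R=\mathbb R(M)$ we have $R^*R=\sum e_{ac}\otimes\mathbb S(M^*V_aV_cM)$. Write $\mathbb S=\Pi+(\mathbb S-\Pi)$. Then (4.1) gives
$$(\mathrm{Tr}\otimes\mathrm{tr})(R^*R)^2\lesssim\|\Gamma\|_{\rm HS}^2+\delta^2\|\mathbb S(1)\|_2^2\lesssim n^2\delta^2 .$$
Thus $Q_0=1(|R|>\gamma)$ satisfies the stronger bound $\operatorname{rank}Q_0\le\gamma^2d$. It remains to bound $Q_0\alpha_i\mathcal W$.

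Commute $\alpha_i$ to the right. The term $Q_0\mathcal W\alpha_i$ is covered by (a). In every other term, one creation operator is replaced by the deterministic column $\sum_ce_c\otimes V_c$. If at least $n$ letters precede this column, (a) applies.

Otherwise, run the recursion up to the column. It does not increase ranks. At the column, let $Q_r$ be the projection onto the range of $(Q_{r-1}\mathsf T_r)^*$. This projection has rank at most $\gamma^2d$, so it is thin. At least $n$ letters follow it, and the proof of (a) applies. ∎

**Step 4: proof of (H1), (H5) and (H3).** Let $\kappa=1-\Omega^*M_{12}\Omega=1-\eta\,\tau(G(\omega_1)G(\omega_2))$. We claim that
$$|\kappa|\gtrsim\theta,\qquad|\Omega^*M_{12}Q|\lesssim|\kappa|\,\|Q\|_2\quad\text{for }Q\perp\Omega,\tag{4.12}$$
and that $|\kappa|\gtrsim1$ if $z_1,z_2$ lie in the same half-plane.

If some $|\operatorname{Im}z_i|\ge5\eta$, then $|\kappa|\ge1/2$ by the Schwarz inequality and (2.1). Suppose this is not the case. If the half-planes agree, then (2.1), (H1) and Cauchy's estimate give $\kappa=1+o(1)$. If they are opposite, (2.1) gives
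$$\kappa=\frac{z_1-z_2}{\omega_1-\omega_2}+O(\eta),\qquad|\kappa|\asymp\frac{|z_1|+|z_2|}{\eta}.$$
In that case $\omega_1,\omega_2$ lie within $O(|\kappa|\eta)$ of $\pm i\eta$. Hence $|G(\omega_1)G(\omega_2)-w^2|\lesssim|\kappa|w^2+1$, and (4.12) follows.

Taking expectations in (4.10) and (4.11), we obtain
$$\mathbb E\,\mathsf G=M+O(\theta^{-C}\varepsilon),\qquad\mathbb E\,\mathfrak G=M_{12}+\kappa^{-1}M_{12}\Pi M_{12}+O(\theta^{-C}\varepsilon).\tag{4.13}$$

To control fluctuations, replace $\mathsf G$ by $\chi MH^{-1}$. Here $\chi$ is an $O(\sqrt\delta)$-Lipschitz cutoff that equals one on $\mathcal K$ and vanishes outside $2\mathcal K$. This changes expectations by an exponentially small amount. We have $\partial_c(MH^{-1})=-MH^{-1}V_cMH^{-1}$. By (4.2), every normalized matrix element of a tensor product of at most four such factors is $\theta^{-C}\sqrt\delta$-Lipschitz. It therefore lies within $\varepsilon$ of its mean w.o.p.

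In particular, $|\tau G'(z)-s|=|\mathrm{tr}\,\Omega(\mathcal G-M)|\le\theta^{-C}\varepsilon$. This proves (H1). By (4.12), (4.13) and (4.6), each deterministic $Q\perp\Omega$ also satisfies, w.o.p.,
$$|\Omega^*\mathfrak GQ|\lesssim\|Q\|_2,\qquad\|\mathbb WQ\|_2\lesssim n\|Q\|_2.\tag{4.14}$$

Let $Y$ be an $\mathfrak a$-regular family of at most $m$ matrices. By (4.7), the two new expressions in (2.4), before recentering, are $\langle\hat Y,\mathfrak G\hat Y\rangle$ and $\sqrt\theta\,\Omega^*\mathfrak G\hat Y$. By (4.12) and (4.13), the first has modulus at most $(1+n^C\theta^{1/4})\mathfrak a^2$. By (4.14), the second has norm $O(n\sqrt\theta\,\mathfrak a)$.

Take $z_{1,2}=\pm i\eta'$ in the second expression, and use $(w')^2=1+G'(i\eta')G'(-i\eta')$. This shows that recentering changes $\tilde Y$ by $O(n\sqrt\theta\,\mathfrak a)$ in the new norm. We conclude that
$$Y\text{ is }(1+1/n)\mathfrak a\text{-regular for }U',\qquad|u'(Y)-u(Y)|\lesssim n\sqrt\eta\,\mathfrak a.\tag{4.15}$$

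For $T$ we must also estimate the covariance between $\mathfrak G_{12}$ and $\mathfrak G_{34}$ in $\langle\hat T,(\mathfrak G_{12}\otimes\mathfrak G_{34})\hat T\rangle$. We use the formula
$$\operatorname{Cov}(f_1,f_2)=\int_0^1\mathbb E\sum_c\partial_cf_1(g)\,\partial_cf_2(g^\rho)\,d\rho,$$
where $g^\rho$ is a $\rho$-correlated copy of $g$. The sum over $c$ produces $\mathbb S$, acting on one copy of $\mathcal H$ from each factor of $\hat T$. The terms with $\mathbb S-\Pi$, and those with a derivative of $\chi$, are at most $\varepsilon\|\hat T\|_2^2$.

In the term with $\Pi$, each $\hat T$ is contracted in these two copies against a vector of Euclidean norm at most $\theta^{-C}$. The result has Euclidean norm at most $\theta^{-C}\|\hat T\|$. The scalar product on $\mathcal M\otimes\mathcal M$ carries a factor $d^{-2}$. By (H4), this term is at most $\theta^{-C}\mu^2d^{-2}$. Thus, if $T$ is $\mathfrak a$-regular, then w.o.p.
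$$|\langle\hat T,(\mathfrak G_{12}\otimes\mathfrak G_{34})\hat T\rangle|\le(1+n^C\theta^{1/4})\mathfrak a^2+\theta^{-C}\mu^2d^{-2}.$$
The last term is smaller than $(h')^2-h^2$.

Up to an error $\theta^{-C}\varepsilon\|\hat T\|_2$, the vector $\Omega^*\mathfrak G_{12}\hat T$ equals $\kappa^{-1}\Omega^*M_{12}\hat T$. The latter is deterministic, orthogonal to $\Omega$, and of norm $O(\|\hat T\|_2)$. Apply (4.14) to it. The second expression in (2.4), and the effect of recentering, are then at most $n^C\sqrt\theta\,\mathfrak a$. This proves (H5).

Recentering changes $\tilde T$ by a tensor of the form
$$\Omega'\otimes B+B\otimes\Omega',\qquad\|B\|\le n^C\|\tilde T\|,\tag{4.16}$$
because $\mathrm{tr}'\,\Omega'\lesssim n$.

To prove (H3), write $\hat T(M)=c_1\Omega+Y_1$ with $Y_1\perp\Omega$. Then $|c_1|\le2(j+1)\mu/\varepsilon$ and $\|Y_1\|_2\le\mu/\varepsilon$. By (4.5) and (H4), $\|\hat T(\mathcal G-M)\|_2\le\theta^{-C}\mu$. Now (4.7), (4.14) and (4.16) show that the new norm of $\hat T'(M')-c_1\Omega'$ is
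$$O(n\sqrt\theta\,\mu/\varepsilon+\theta^{-C}\mu)=o(\mu/\varepsilon).$$

**Step 5: proof of (H2).** Restrict the variables of $b_1$ to polynomials of degree at most one. On this space consider
$$Y=b_1\mathsf Gb_1^*-s\Omega .$$
It is a matrix polynomial in $g$, of size $(m+1)N$. Its two blocks are $\mathbb S(\mathsf G)-s\Omega$ and $\mathbb S(\mathsf G)-s\Omega+\mathbb R(\mathsf G)$.

We have $b_1\mathcal O^\dagger=b_1-\mathcal E_{10}\mathcal O^\dagger$ and $\mathcal Ob_1^*=b_1^*-\mathcal O\mathcal E_{01}$. Therefore (4.10) gives
$$Y=\mathcal E_{11}-b_1M\mathcal O\,\mathcal E_{01}-\mathcal E_{10}\,\mathcal O^\dagger Mb_1^*+b_1M\mathcal O\,\mathcal E_{00}\,\mathcal O^\dagger Mb_1^*+O(\theta^{-C}\varepsilon^2).$$
Insert this into $Y\mathsf G(iy)Y^*$, and replace $\mathsf G(iy)$ by $\mathsf G_0(iy)$. The error is $O(\theta^{-C}\varepsilon^3)$. What remains is a signed sum of at most $\theta^{-C}$ terms of the form
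$$(\mathcal W_1^*\mathcal E_{il}\mathcal W_2)\,M(\omega(iy))\,(\mathcal W_3^*\mathcal E_{i'l'}\mathcal W_4)^*,$$
where the $\mathcal W_r$ are words.

By Lemma 4.1(b) and its adjoint, the terms containing a word longer than $2n$ sum to $O(\theta^{-C}\gamma)$. Let $Z$ be the sum of the other terms. There are at most $n^C$ of them, and each has degree $O(n)$ in $a,a^*$. By (4.8) and (4.9),
$$\|Z\|_{(n^{11})}\le n^C\varepsilon^2,\qquad\|Y\mathsf G(iy)Y^*-Z\|\le\varepsilon^2 .$$
Apply Lemma A.1(b) to the imaginary parts, with $r=n^4$. Together with (4.6), it gives $\|YW^*\|\le n^C\varepsilon$ w.o.p. Hence
$$\theta\,\|WYW^*\|\le n^C\sqrt\theta\,\varepsilon .$$
By (4.7), this bounds $\tilde{\mathbb S}(M')-s\Omega'$ and $\tilde{\mathbb R}(M')$.

Recentering subtracts $t_a\Omega'$ from $\tilde V_a$, where $|t|^2\le\theta^{-C}\|\Gamma\|\le\theta^{-C}\delta$. The same bounds therefore hold for $\mathbb S'$ and $\mathbb R'$.

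Finally, the new (H3) and (2.3) show that $\mathbb S'(M')-\tau(G')\Omega'$ has new Hilbert norm $O(\delta)$. Pairing both estimates with $\Omega'$ gives $|s-\tau G'|\le n^C\sqrt\theta\,\varepsilon$. This proves (H2).

**Step 6: proof of (H4).** We first show that $T_1$ is essentially supported on a thin subspace. On the one hand, $\|\mathrm{tr}_1\hat T^2\|\le d\,\|\hat T\|_2^2$. On the other hand,
$$\mathrm{tr}_1\mathbb S^2=\sum_{a,c}\Gamma_{ac}V_aV_c\le\|\Gamma\|\,\mathbb S(1),\qquad\|\Gamma\|\lesssim n^2h+d^{-1},\qquad\|\mathrm{tr}_1\Pi^2\|\lesssim d^{-2}.$$
With (2.3), we get $\|\mathrm{tr}_1\hat T^2\|\le n^C\min(dh^2,\,h+d^{-1})$. Use the first entry when $d\le\mu^{-3}$, and the second otherwise. This gives
$$\|\mathrm{tr}_1T_1^2\|\le n^C\mu^2\delta/\varepsilon\le\gamma^6\mu^2 .$$
So $Q_0=1(|T_1|>\gamma^2\mu)$ is thin with respect to either copy of $\mathcal H$. The projection onto $\Omega$ is thin as well.

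Let $\mathcal J(Q,c)=Q_0Q+c\Omega$, a map from $\mathcal M\oplus\mathbb C$ to $\mathcal M$. Words acting on different copies commute. Lemma 4.1(a) therefore gives
$$\|\mathcal J^*\mathcal O_L^\dagger M_L\mathcal O_R^\dagger M_R\|+\|\mathcal O_L\mathcal O_R\mathcal J\|\le n^C .$$
By (4.11), for a suitable $C$ the Hermitian matrix polynomial
$$\Psi=|\mathcal J^*\mathfrak G\mathcal J|^2-n^C\,|\Omega^*\mathfrak G\mathcal J|^2$$
satisfies $-\theta^{-9}\le\Psi\le n^C$ as a form on $\mathcal F_K$. Apply Lemma A.1(a) to $\Psi+\theta^{-9}$, with $r=\lceil\theta^{-10}\rceil$. It shows that $\Psi\le n^C+1$ w.o.p. Thus, simultaneously for all $Y,Y'$ in the image $\mathcal Y$ of the unit ball under $\mathcal J$,
$$|\langle Y',\mathfrak GY\rangle|\le n^C\big(1+|\Omega^*\mathfrak GY|\big).\tag{4.17}$$

Define
$$\phi(z_1,z_2;Y)=\tau\big[(1+G'(z_1)G'(z_2))\,w^{-1/2}Yw^{-1/2}\big]=\Omega^*\mathfrak GY+o(\|Y\|_2).$$
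If $z_1,z_2$ lie in the same half-plane, then $|\Omega^*\mathfrak G\Omega|\lesssim1$ by (4.13). Taking $Y=\Omega$ in (4.17), and conjugating, we find that $|\phi(z_1,z_2;\cdot)|\le n^C$ on $\mathcal Y$ for such pairs.

By the new (H1), $\phi(i\eta',-i\eta';\Omega)\asymp1/\theta$. The same argument then shows that the linear functional
$$c(Y)=\frac{\phi(i\eta',-i\eta';Y)}{\phi(i\eta',-i\eta';\Omega)}$$
is bounded by $n^C$ on $\mathcal Y$. Put $Y^0=Y-c(Y)\Omega$.

By (2.1), $\tan(z_1-z_2)\,\phi(z_1,z_2;Y^0)$ is the difference of the values of one function at $z_1$ and $z_2$. Pass from $iy_1$ to $-iy_2$ through $i\eta'$ and $-i\eta'$. The middle increment vanishes, and each of the other two stays in one half-plane. Hence $|\phi(iy_1,-iy_2;Y^0)|\le n^C$ for all $y_1,y_2\ge\eta'$.

Now (4.17) and (4.6) give $\|\mathbb WY^0\|_2\le n^C$. In other words,
$$\mathbb WQ_0=\theta^{-1}\Omega'\,c(Q_0\,\cdot\,)+O(n^C)$$
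in operator norm. The old norm of $\Omega'$ is of order $\sqrt\theta$, and $\|T_1-Q_0T_1Q_0\|\le\gamma^2\mu$. It follows that
$$\theta\,\mathbb WT_1\mathbb W^*=c_2\Pi'+O(n^C\sqrt\theta\,\mu),\qquad|c_2|\le n^C\mu .$$
Also $\theta\,\mathbb W\Pi\mathbb W^*=\Pi'$. Recentering changes $\Pi'$ by $O((d')^{-2})$. As in (4.16), it multiplies the error term by at most $n^C$. This proves (H4), and Lemma 2.2. ∎

## 5. Delocalization of eigenvectors

To prove Theorem 1.2, we add three conditions to the definition of a good matrix at level $j$:

1. $|\langle e,G(z)e\rangle|\le(1+1/n)^j\eta_0^{-2}$ on $\mathcal C_{\eta_j}$.
2. $Y$ is $(1+1/n)^j\eta_0^{-2}$-regular.
3. $|u(Y)-\tau Y|\le(j+1)\eta_0$.

The first two are trivial at level $0$. By (4.13) and concentration, w.o.p.
$$|\langle e,(G'(z)-G(\omega))e\rangle|\le\theta^{-C}\varepsilon\,\langle e,we\rangle .$$
Together with (2.2), this propagates the first condition. The second is propagated by (4.15).

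As long as $\eta_j\ge\eta_0^8$, the third condition holds w.o.p. directly, by (1.2) and (3.5). On smaller scales, (4.15) shows that $u(Y)$ changes by less than $\eta_0$ in each step. The induction (2.5) therefore gives all three conditions at $\eta=\eta_{j_*}$ w.o.p.

Let $\psi$ be a normalized eigenvector whose quasi-energy lies within $\eta$ of zero. Then
$$|\langle e,\psi\rangle|^2\lesssim\eta\operatorname{Im}\langle e,G(i\eta)e\rangle\lesssim\eta\,\eta_0^{-2},$$
$$|\langle\psi,Y\psi\rangle-u(Y)|^2\lesssim N\eta^2\|\hat Y\|_2^2\lesssim n^2N\eta^2\eta_0^{-4}.$$
Since $N\eta\le\delta^{-2}$, both right-hand sides are at most $n^{C_0}/N$ when $C_0$ is large enough. A union bound over the energy grid, and over $e$ and the $N$ coordinate vectors, completes the proof. ∎

## Appendix: From Fock space bounds to moment bounds

For a Hermitian matrix polynomial $\Psi(g)$, let $\|\Psi\|_{L^{2r}}^{2r}$ be the expected normalized trace of $\Psi^{2r}$. If $\Psi$ has size at most $N^C$, Markov's inequality gives
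$$\mathbb P(\|\Psi\|>t)\le N^C\big(\|\Psi\|_{L^{2r}}/t\big)^{2r}.$$
Part (b) of the following lemma is what avoids the loss of a factor $K$ in Step 5.

**Lemma A.1.** *Suppose $r\deg\Psi\le K$.*

*(a) The norm $\|\Psi\|_{L^{2r}}$ is at most the norm of the compression of $\Psi$ to $\mathcal F_K$.*

*(b) Let $Z$ be a polynomial of degree at most $l$ in $a,a^*$, with matrix coefficients, where $l\ge2$. If $Cr^2l^2\le k\le K$, then*
$$\|\Psi\|_{L^{2r}}\lesssim\|Z\|_{(k)}+\|\Psi-Z\|_{(K)} .$$

*Proof.* For (a), apply $\Psi$ to the constant identity matrix $r$ times. All the resulting vectors lie in $\mathcal F_K$.

For (b), let $g'$ be an independent copy of $g$. Consider the isometry $I_\rho\xi(g,g')=\xi(\rho g+\sqrt{1-\rho^2}\,g')$. It preserves degrees and satisfies $a_cI_\rho=\rho I_\rho a_c$. Put $\mathcal P_\rho Z=I_\rho^*(Z\otimes1)I_\rho$.

The map $\mathcal P_\rho$ does not increase any of the norms $\|\cdot\|_{(k)}$. Normal ordering shows that $\mathcal P_\rho Z$ is a polynomial of degree at most $l$ in $\rho$. On multiplication operators, $\mathcal P_\rho$ is the Ornstein–Uhlenbeck average $\mathbb E_{g'}\Psi(\rho g+\sqrt{1-\rho^2}\,g')$.

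By the extremal property of Chebyshev polynomials, every polynomial $f$ of degree at most $l$ satisfies $|f(1)|\lesssim\sup\{|f(\rho)|:|\rho|\le1-l^{-2}\}$. Hence there is a signed measure $\varpi$ on this interval, of total variation $O(1)$, with $\int f\,d\varpi=f(1)$ for all such $f$.

Let $\bar\Psi=\int\mathcal P_\rho\Psi\,d\varpi$. Since $\int\mathcal P_\rho Z\,d\varpi=Z$, part (a) gives
$$\|\Psi-\bar\Psi\|_{L^{2r}}+\|\bar\Psi-Z\|_{(K)}\lesssim\|\Psi-Z\|_{(K)} .$$
If $\|\Psi\|_{L^{2r}}>2\|\bar\Psi\|_{L^{2r}}$, this proves the claim. Assume the opposite.

Gaussian integration by parts and Bessel's inequality give $\sum_c(\partial_c\mathcal P_\rho\Psi)^2\le l^2\,\mathcal P_\rho(\Psi^2)$ on the support of $\varpi$. Therefore $\Theta=\sum_c(\partial_c\bar\Psi)^2$ satisfies $\|\Theta\|_{L^r}\lesssim l^2\|\bar\Psi\|_{L^{2r}}^2$.

Regard $\xi=\bar\Psi^r$ as a vector in $L^2$, and let $\tau$ denote the normalized trace. The divided differences of $t\mapsto t^r$ satisfy
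$$\Big|\frac{t_1^r-t_2^r}{t_1-t_2}\Big|^2\le\frac{r^2}2\big(t_1^{2r-2}+t_2^{2r-2}\big).$$
Together with Hölder's inequality, this gives
$$\sum_c\|\partial_c\xi\|^2\le r^2\,\mathbb E\,\tau(\Theta\bar\Psi^{2r-2})\lesssim r^2l^2\|\xi\|^2 .$$
The left side is the quadratic form of the degree operator $\sum_ca_c^*a_c$. So the projection of $\xi$ onto $\mathcal F_k$ has norm at least $\|\xi\|/2$. Writing $\xi=\bar\Psi\cdot\bar\Psi^{r-1}$, we conclude that
$$\tfrac12\|\bar\Psi\|_{L^{2r}}^r\le\|\bar\Psi\|_{(k)}\,\|\bar\Psi\|_{L^{2r}}^{r-1}.$$
This proves (b). ∎
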